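\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\renewcommand{\P}{\mathbb P}
\newcommand{\A}{\mathbb A}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\G}{\mathbb G}
\newcommand{\fp}{\mathfrak p}
\newcommand{\Ind}{\operatorname{Ind}}

\begin{document}
\title{Exact translation lengths for plane Cremona transformations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The plane Cremona group $Cr_2(k)$ over a field $k$ acts by isometries on an infinite-dimensional hyperbolic space [CL]. The \emph{translation length} of an element $g$ is $L(g)=\log\lambda(g)$, where $\lambda(g)=\lim\deg(g^n)^{1/n}$ is the \emph{dynamical degree}. Diller and Favre [DF] proved that $\lambda(g)$ is an algebraic integer, but their proof does not find it.

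Shepherd-Barron [SB] raised the problem of obtaining $L(g)$ effectively from the formulas that define $g$. He treated the \emph{special quadratic transformations} $g=\sigma\alpha$, where $\sigma(x:y:z)=(yz:xz:xy)$ and $\alpha$ is a linear involution. For these he showed [SB, Theorem 1.1] that $\log2-\epsilon<L(g)\le\log2$ if $3p$ explicit points, with $p\ge12/\epsilon$, are in general position. Xie [X2] has since given an algorithm that approximates the dynamical degrees of any dominant rational map to any prescribed accuracy. However, approximation does not identify the number. The dynamical degrees of quadratic maps accumulate at $2$ from below, so no approximation can confirm that $L(g)=\log2$.

Our first result is that $L(g)$ can be computed exactly, for every $g$ and in every characteristic. Every Cremona transformation is defined over a finitely generated field, and we take this to be given as an explicit finite extension of $\Q(t_1,\dots,t_r)$ or $\F_p(t_1,\dots,t_r)$.

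\begin{theorem}[= Theorem \ref{algorithm}]\label{A}
There is an algorithm that takes a finitely generated field $k$ and an element $g$ of $Cr_2(k)$ and returns
\begin{enumerate}
\item a blow-up of $\P^2_{\bar k}$ on which $g$ is algebraically stable;
\item the rational function $\sum_{n\ge0}\deg(g^n)t^n$;
\item the minimal polynomial of $\lambda(g)$, and the type of $g$ (elliptic, parabolic or hyperbolic).
\end{enumerate}
\end{theorem}

Over a number field the $\epsilon$ in Shepherd-Barron's theorem can be removed altogether. Let $H(g)$ be the absolute multiplicative height of the vector of coefficients of $g$.

\begin{theorem}[= Theorem \ref{maximal} and Example \ref{sharp}]\label{B}
Fix $d\ge2$ and a number field $K$, and let $g\in Cr_2(K)$ have degree $d$.
\begin{enumerate}
\item There is a computable $C$, depending only on $d$ and $[K:\Q]$, such that if $\deg(g^p)=d^p$ for a single $p\ge C\,H(g)^C$, then $L(g)=\log d$.
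\item Whether $L(g)=\log d$ can be decided in polynomial time.
\item A positive power of $H(g)$ is needed in (1), even for special quadratic transformations over $\Q$.
\end{enumerate}
\end{theorem}

For $g=\sigma\alpha$, the $2p$-general position of [SB] implies that $\deg(g^p)=2^p$, so (1) applies directly to his situation.

One would like the whole of Theorem \ref{A} to run in polynomial time too. This is impossible, by a very wide margin. Put $\exp_0(x)=x$ and $\exp_{j+1}(x)=2^{\exp_j(x)}$. A quantity is \emph{elementary} in $x$ if it is at most $\exp_j(x)$ for a fixed $j$.

\begin{theorem}\label{C}
\begin{enumerate}
\item {\rm(= Theorem \ref{time})} There is an absolute constant $c$ such that, if $g\in Cr_2(\Q)$ has degree $d$ and is written with $s$ bits, then the minimal polynomial of $\lambda(g)$ can be computed in time $\exp_{cd}(s)$.
\item {\rm(= Theorem \ref{tower})} For every $j$ there is a one-parameter family $g_a\in Cr_2(\Q(a))$ such that, for all sufficiently large integers $a$,
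\[ [\Q(\lambda(g_a)):\Q]\ \ge\ \exp_j(a). \]
\end{enumerate}
\end{theorem}

So the problem is elementary in each fixed degree, but no algorithm solves it in elementary time in all degrees: the answer is too long to write down. We do not determine the least possible height of the tower as a function of $d$.

The positive results rest on one principle: away from periodic curves, the height along an orbit of a hyperbolic map has no large local maximum. Height inequalities of this kind go back, for surface automorphisms, to Kawaguchi [K]. For rational maps they were derived from big divisors by Wang [W], Matsuzawa and Wang [MW] and Xie [X2], and in families by Matsuzawa and Sano [MS]. Those inequalities hold on an open subset, which an orbit might leave many times. We need an effective version that fails only on periodic curves. For Theorem \ref{B} we combine it with the determinant method of Bombieri--Pila [BP] and Heath-Brown [HB]. The lower bound in Theorem \ref{C} comes from a construction in which infinitely near points run through nested loops. Its link with $\lambda(g)$ uses orbit data, as in Bedford and Kim [BK], and a gap argument like that of Lenstra [Le] for lacunary polynomials.

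We do not consider tightness, the other subject of [SB]; for that see [CGL].

\section{Background and motivation: stable models and the orbit problem}

Let $f$ be a birational self-map of a smooth projective rational surface $X$ over an algebraically closed field. A \emph{bubble point} of $X$ is a point of $X$ or an infinitely near point. Its \emph{depth} is $0$ in the first case, and increases by $1$ at each blow-up. A bubble point $z$ fails to be a base point of $f$ exactly when $f$ induces a local isomorphism from $z$ to a bubble point $f^\bullet(z)$, each being regarded as a point on a blow-up of $X$. Then $f^\bullet$ is a bijection from the complement of the base points of $f$ to the complement of those of $f^{-1}$. The base points of depth $0$ form the set $\Ind(f)$. A Cremona transformation of degree $d$ has at most $3(d-1)$ base points.

Let $U\subset X$ be the open set where $f$ is a local isomorphism; $f$ is injective on $U$. A \emph{path} of length $n\ge0$ is a sequence $x_0,\dots,x_n$ in $X$ with $x_i\in U$ and $f(x_i)=x_{i+1}$ for $i<n$. It is \emph{simple} if its points are distinct, and \emph{destabilizing} if $x_0\in\Ind(f^{-1})$ and $x_n\in\Ind(f)$. A path that starts in $\Ind(f^{-1})$ is simple, because $x_0\notin f(U)$.

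\begin{proposition}[Diller and Favre {[DF]}]\label{DF}
\begin{enumerate}
\item If there is no destabilizing path, then $f$ is algebraically stable; that is, $(f^n)^*=(f^*)^n$ on $\operatorname{Pic}X$ for all $n\ge0$.
\item If $X=\P^2$ and $\deg f=d$, then $\deg(f^p)=d^p$ if and only if no destabilizing path has length $\le p-2$.
\item Blowing up the points of a destabilizing path reduces the number of base points of $f$.
\end{enumerate}
\end{proposition}

\begin{proof}
The equalities in (1) and (2) fail exactly when a curve is contracted and then carried into $\Ind(f)$ by the iterates in question. The last visit of its image to $\Ind(f^{-1})$ starts a destabilizing path. For (3), let $z$ be a bubble point other than the $x_i$ that is not a base point. Then $f^\bullet(z)$ is not one of the $x_i$. So no base point is created, while $x_n$ is removed.
\end{proof}

To make this effective we must decide whether there is a path between two given points. For linear maps this is the orbit problem of Kannan and Lipton [KL]. The difficulty is to know when to stop looking, and the next example shows that the answer depends on more than the degree. It is a special quadratic version of an example of Xie in [SC, \S4].

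\begin{example}\label{sharp}
For an integer $n\ge4$ put $\mathbf 1=(1,1,1)$ and
\[ \alpha(v)=v-2(a_1v_1+a_2v_2+a_3v_3)\mathbf 1,\qquad a_1=\frac{n-1}{2n},\quad a_2=a_3=\frac{n+1}{4n}. \]
Then $\alpha$ is an involution, and $g=\sigma\alpha$ has $H(g)=O(n^2)$. Parametrize the line through $\mathbf 1$ and the $i$th vertex $e_i$ by $(u-1)\mathbf 1+2e_i$. It meets the triangle $xyz=0$ at $u=1$, the vertex, and at $u=-1$. On it $\sigma(u)=-u$ and $\alpha(u)=c_i-u$, where $c_1=2/n$ and $c_2=c_3=(n-1)/n$. So the path from $e_i$ consists of the points $u=1-jc_i$, and it stops, at a point of $\Ind(g)$, only if $(j+1)c_i=2$. Thus there is just one destabilizing path, and its length is $n-1$. Therefore $\deg(g^n)=2^n$, but $L(g)<\log 2$.
\end{example}

\section{Hyperbolic space}

We recall what we need from [CL] and [BC]. The completed direct limit of the real N\'eron--Severi spaces of the blow-ups of $X$ carries a Lorentzian intersection form. The map $f$ acts on it by an isometry $f_*$, with inverse $f^*$. For $X=\P^2$ the space has an orthogonal basis consisting of the class $\ell$ of a line and one class $e_z$, with $e_z^2=-1$, for each bubble point $z$. If $z$ is not a base point then $f_*e_z=e_{f^\bullet z}$. The span of $\ell$ and the classes of the base points of $f$ is mapped onto the corresponding span for $f^{-1}$.

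We use the following known facts, which hold in every characteristic.

If $f$ is hyperbolic, then $\lambda=\lambda(f)$ is an algebraic integer whose other conjugates lie in the closed unit disc [DF], and $\lambda$ is at least Lehmer's number $1.176\ldots$ [BC]. If also $X=\P^2$, then the classes
\[ \theta_+=\lim_{n\to\infty} f^n_*\ell/\deg(f^n),\qquad \theta_-=\lim_{n\to\infty} f^{n*}\ell/\deg(f^n) \]
are isotropic and satisfy $f_*\theta_+=\lambda\theta_+$, $f^*\theta_-=\lambda\theta_-$, $\theta_\pm\cdot\ell=1$ and $0\le\theta_\pm\cdot e_z\le1$.

If $f$ is parabolic, then its degrees grow linearly or quadratically and it preserves a pencil of curves (Gizatullin, Diller--Favre, Cantat; see [BC] and [CGL]). If $f$ is elliptic, then its degrees are bounded and a power of $f$ is conjugate to an automorphism of a minimal rational surface; this power, or its square, again preserves a pencil.

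Embed $X$ in $\P^M$ with hyperplane class $H$, and put $d_n=H\cdot f^{n*}H=d_{-n}$. Xie ([X2], refining [X1]) proved that
\begin{equation}\label{xie}
\lambda(f)\ge d_2/(4d_1).
\end{equation}

\begin{lemma}\label{growth}
We have $d_n\le d_0(2d_1)^n$. If $f$ is hyperbolic, then $d_{2n}>(\lambda^n-2)d_n$.
\end{lemma}

\begin{proof}
The first statement is the triangle inequality. For the second, write $H=x+w$, with $x$ in the plane spanned by the axis of $f$ and $w$ orthogonal to that plane. Put $a=x\cdot x$ and $L=\log\lambda$. Then $|w\cdot f^{n*}w|\le a-d_0<a$, so that $|d_n-a\cosh nL|<a$. Hence
\[ d_{2n}>a(\cosh2nL-1)=2a(\cosh nL-1)(\cosh nL+1)\ge(2\cosh nL-2)\,d_n.\qedhere \]
\end{proof}

Since $1.176^{12}>6$, the lemma and \eqref{xie} give the following test.

\begin{corollary}\label{test}
A Cremona transformation $g$ is hyperbolic if and only if $\deg(g^{24})>4\deg(g^{12})$.\qed
\end{corollary}

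\section{Heights and formulas}

Let $k$ be a finite extension of $k_0=\F_p(t_1,\dots,t_r)$ or $\Q(t_1,\dots,t_r)$. Write a point of $\P^M(k_0)$ with coprime coordinates $a_i$ in $\F_p[t]$ or $\Z[t]$. Its height is $\max\deg a_i$ in the first case, and
\[ \max\deg a_i+\int_{(S^1)^r}\log\max|a_i| \]
in the second. These heights come from families of absolute values that satisfy a product formula (see [Mo] and [CM]). In the second case the family consists of the degree, the evaluations at points of $(S^1)^r$, and the valuations at the primes of $\Z[t]$, each weighted by its degree plus its logarithmic Mahler measure. So $h$ extends to $\P^M(\bar k)$, and for number fields it is the usual logarithmic height. Let $x^{(m)}$ denote the point whose coordinates are the $m$th powers of those of $x$. The usual proofs give the following properties.

\begin{enumerate}
\item[(H1)] $h(x^{(m)})=m\,h(x)$ and $h(x\otimes y)=h(x)+h(y)$.
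\item[(H2)] Let $F$ be a tuple of multihomogeneous forms of multidegree $(m_i)$, each with at most $\nu$ terms. If $F(x_1,x_2,\dots)\ne0$, then its height is at most $\sum m_ih(x_i)+h(F)+\log\nu$.
\item[(H3)] One can compute an upper bound for the height of a given point, and for the number of points of $\P^M$ that have height $\le B$ and degree $\le D$ over $k_0$. If $k_0=\Q$ the latter bound is elementary, and it is $e^{O(B+1)}$ when $M$ and $D$ are fixed.
\end{enumerate}

For (H3), note that a bound on the degree and Mahler measure of an integer polynomial bounds its coefficients, and that the heights of an algebraic element and of its minimal polynomial bound each other.

By a \emph{group} we shall mean $\G_a$ or $\G_m$ in $\P^1$, or an elliptic curve in Weierstrass form in $\P^2$. We write all of them additively. We let $h(G)$ be the height of the Weierstrass equation, or $0$ in the first two cases.

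\begin{lemma}\label{group}
There is an absolute constant $C$ such that, if $G$ is a group, $a\in G$, $b=na$ and $0\le j\le n$, then $h(ja)\le C(1+h(G)+h(a)+h(b))$. In particular, one can decide whether a given point is a multiple of $a$, and whether $a$ has finite order.
\end{lemma}

\begin{proof}
On $\G_m$ we have $h(ja)=j\,h(a)$. On an elliptic curve the N\'eron--Tate height is quadratic and differs from $h$ by $O(1+h(G))$. On $\G_a$, with $a\ne0$, we have $h(ja)\le h(j)+h(a)$ and $h(j)\le h(n)\le h(a)+h(b)$ in characteristic $0$, while $h(j)=0$ in characteristic $p$. The last statement follows from (H3), since the multiples of $a$ up to the first that equals $b$ are distinct.
\end{proof}

Now work over $\bar k$, with $X\subset\P^M$ and $f$ as before. Let $U_N$ be the dense open set of midpoints of paths of length $2N$. An irreducible curve $C$ is \emph{periodic} if, for some $r\ge1$, a general point of $C$ starts a path of length $r$ that ends on $C$. The union of the curves $f^i(C)$ is then a \emph{cycle}. A path that meets a cycle lies in it.

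A \emph{chart} for a periodic curve $C$ consists of an integer $r$ as above and, unless $f^r$ is the identity on $C$, the following data:
\begin{itemize}
\item a group $G$, a point $a\in G$ and a dense open subset $C^\circ$ of $C\cap U_r$;
\item tuples of forms that define an isomorphism $u$ from $C^\circ$ to an open subset of $G$, and its inverse, such that $u\circ f^r=u+a$ as rational maps.
\end{itemize}
Every periodic curve has a chart. Indeed, an automorphism of the normalization of $C$ is a translation of $\G_a$ or $\G_m$ in genus $0$, has a translation as its $12$th power in genus $1$, and has finite order in higher genus.

A \emph{halving formula} of radius $N$ is an $(M+1)$-tuple $F$ of forms in $2N+1$ sets of homogeneous coordinates, all of the same multidegree. Let $m\ge1$ be its total degree. We say that $F$ \emph{holds} at $x\in U_N$ if $F(f^{-N}x,\dots,f^Nx)$ is non-zero and represents the point $x^{(2m)}$.

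A \emph{certificate} for $f$ consists of an integer $N$, finitely many halving formulas of radius $N$, and a finite union $Z$ of cycles, with a chart for each component, such that \emph{at every point of $U_N-Z$ one of the formulas holds}. Its \emph{size} is the largest of $N$, the integers $r$, the numbers and degrees of the curves and forms involved, and the numbers of points in the sets $C-C^\circ$ and $G-u(C^\circ)$.

We shall show that hyperbolic maps have certificates. Call a quantity \emph{bounded} if it is elementary in $M+d_0+d_1$.

\begin{lemma}\label{sections}
Let $W$ be a smooth projective curve or surface. Let $\psi:W\to\P^{M'}$ and $\phi:W\to\P^M$, with $M\ge2$, be morphisms that are birational onto their images, with hyperplane classes $A$ and $B$. Put $\delta=\deg\psi(W)$ and $m=10(M+1)\delta^2$. Let $c$ be a positive integer such that $\delta>c\deg B$ if $W$ is a curve, and $\delta>2c\,A\cdot B$ if $W$ is a surface. Then there are a non-zero section $s$ of $m(A-cB)$ and forms $F_j$ of degree $m$ such that $F_j(\psi)=s\,\phi_j^{cm}$ for $j=0,\dots,M$.
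\end{lemma}

\begin{proof}
Let $V\subset H^0(mA)$ be the space of forms of degree $m$ in $\psi$. We need $s\phi_j^{cm}\in V$ for all $j$, so it is enough to show that
\[ h^0(m(A-cB))>(M+1)\operatorname{codim}V. \]
A general projection maps $\psi(W)$ birationally onto a hypersurface of degree $\delta$. So $\dim V\ge\delta(m-\delta)$ for a curve, and $\dim V\ge\delta(m-\delta)^2/2$ for a surface.

For a curve, $h^0(mA)\le\delta m+1$. So $\operatorname{codim}V\le2\delta^2$, while $h^0(m(A-cB))\ge\dim V-cm\deg B\ge m-\delta^2$.

For a surface, general members of the linear systems defined by $\psi$ and $\phi$ are integral. Restricting repeatedly to the first gives $h^0(mA)\le\sum_{i=0}^m(i\delta+1)$, so that $\operatorname{codim}V\le3\delta^2m$. Restricting $cm$ times to the second gives
\[ h^0(m(A-cB))\ge\dim V-cm(m\,A\cdot B+1)\ge m^2/2-2\delta^2m. \]
In both cases the choice of $m$ gives the required inequality.
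\end{proof}

\begin{lemma}\label{dichotomy}
Assume that $f$ is hyperbolic.
\begin{enumerate}
\item Let $c$ be a positive integer. There are integers $n,m$, an effective divisor $Z_c$ and a tuple $F$ of forms of bidegree $(m,m)$ such that $F(f^{-n}x,f^nx)$ is non-zero and represents $x^{(cm)}$ for all $x\in U_n-Z_c$. The numbers $n$, $m$ and $\deg Z_c$ are bounded in terms of $c$.
\item Let $C$ be an irreducible curve. There is an $N$, bounded in terms of $\deg C$, such that either $C$ misses $U_N$, or $C$ is periodic with period $\le N$, or $\deg f^i(C)>2\deg C$ for some $|i|\le N$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Choose $n$ minimal with $1.176^n\ge2c+2$. Let $\phi:W\to X$ be the minimal resolution of $f^{\pm n}$, and let $\psi$ be $(f^{-n},f^n)$ followed by the Segre embedding. By Lemma \ref{growth},
\[ \delta=2d_0+2d_{2n}>4cd_n=2c\,A\cdot B. \]
Apply Lemma \ref{sections}, and let $Z_c$ be the image of the divisor of $s$. Its degree is at most $2md_n$.

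(2) Comparing degrees in (1) shows that any curve $C'$ that meets $U_n$ and is not contained in $Z_c$ satisfies
\[ c\deg C'\le\deg f^n(C')+\deg f^{-n}(C'). \]
Take $c=4\deg C+1$ and $N=n+\deg Z_c$. If the first and third alternatives fail, then the curves $f^i(C)$ with $0\le i\le\deg Z_c$ all violate this inequality. So they are components of $Z_c$, and two of them coincide.
\end{proof}

\begin{proposition}\label{certificate}
Every hyperbolic $f$ has a certificate. In characteristic $0$ it has one of bounded size.
\end{proposition}

\begin{proof}
Lemma \ref{dichotomy}(1), with $c=4$, gives a halving formula that holds off $Z_4$. Apply Lemma \ref{dichotomy}(2) to each component $C$ of $Z_4$. In the first case $C$ can be ignored after increasing $N$. In the second, put its cycle into $Z$. In the third, apply Lemma \ref{sections} to the normalization of $C$, with $\psi=f^i$ and $c=2$. This gives a halving formula that holds on $C\cap U_N$ outside the zeros of $s$. Finitely many points remain. At such a point $x$, use the formula of degree $1$ that is the product of a fixed coordinate vector for $x^{(2)}$ with a linear form that does not vanish at $x$.

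The numbers and degrees of these curves, forms and points are bounded, by the two lemmas and B\'ezout's theorem. It remains to bound the charts. The integers $r$ are bounded, by Hurwitz's theorem when the genus is at least $2$. The coordinates of $u$ and $u^{-1}$ are functions of bounded degree on curves of bounded degree. Such a function $v$ is a ratio of forms of bounded degree: in the notation of Lemma \ref{sections} the codimension of $V$ is at most $2\delta^2$, so that $V\cap vV\neq0$ for a bounded $m$. Finally, B\'ezout's theorem bounds the number of points that must be omitted.
\end{proof}

\section{Paths and stability}

We specify $X$ and $f$ by equations for $X$ and for the graph of $f$. To be a certificate of a given size is a first-order condition on the coefficients involved. So, by elimination of quantifiers over $\bar k$, a certificate can be found by trying each size in turn. The same goes for charts.

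Fix a certificate, and let $x_0,\dots,x_n$ be a path that avoids $Z$. For $N\le i\le n-N$ one of the formulas holds at $x_i$. By (H1) and (H2), $h(x_i)\le\frac12\max_jh(x_j)+c$, where $c$ is the largest of the numbers $h(F)+\log\nu$ attached to the formulas. Taking $i$ where the height is greatest gives
\begin{equation}\label{max}
\max_i h(x_i)\le\max\bigl\{\,2c,\ \ h(x_i)\text{ for }i<N\text{ or }i>n-N\,\bigr\}.
\end{equation}

\begin{proposition}\label{orbit}
Given $X$, $f$ and $x,y\in X(\bar k)$, one can compute an upper bound for the length of a simple path from $x$ to $y$. So one can decide whether there is a path from $x$ to $y$.
\end{proposition}

\begin{proof}
Let $x_0,\dots,x_n$ be such a path. Its points are rational over a known finite extension of $k_0$. Any fixed number of its first points can be computed from $x$, and of its last points from $y$.

\emph{Case 1: $x$ lies on a periodic curve $C$ with a known chart.} If $f^r$ is the identity on $C$ then $n<r$. Otherwise put
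\[ J=\{\,j:\ 0\le j\le n/r,\ x_{rj}\in C^\circ\}. \]
Since the path is simple, $J$ omits at most $\#(C-C^\circ)$ values of $j$. We may suppose that $J$ is not empty; let $j_0$ and $j_1$ be its least and greatest elements. For $j\in J$,
\begin{equation}\label{translate}
u(x_{rj})=u(x_{rj_0})+(j-j_0)a,
\end{equation}
because the identity $u\circ f^{r(j-j_0)}=u+(j-j_0)a$ holds wherever both sides are regular. The points $x_{rj_0}$ and $x_{rj_1}$ lie within a known number of steps of $x$ and $y$. So we can bound the height of $(j_1-j_0)a$. By Lemma \ref{group} we can then bound the heights of the distinct points $(j-j_0)a$, for $j\in J$. Now (H3) bounds $\#J$, and so $n$.

\emph{Case 2: $f$ is hyperbolic.} Find a certificate. If $x\in Z$, use Case 1. Otherwise the path avoids $Z$, and \eqref{max} and (H3) bound $n$.

\emph{Case 3: $f$ is not hyperbolic.} A power of $f$ preserves a pencil. So exhaustive search finds $r\ge1$, a non-constant map $v:X\dashrightarrow\P^1$ and $\gamma\in PGL_2$ with $v\circ f^r=\gamma\circ v$. If $v$ is undefined at $x$, then it is undefined at every $x_{rj}$, and this bounds $n$. Otherwise $v(x_{rj})=\gamma^jv(x)$. Since $\gamma$ is a translation of $\G_a$ or $\G_m$, Lemma \ref{group} decides whether $v(x)$ has an infinite orbit under $\gamma$. If it has, then the same lemma bounds $n$, because the last $x_{rj}$ is within $r$ steps of $y$.

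If the orbit is finite, replace $r$ by a multiple so that $\gamma$ fixes $v(x)$. Let $C$ be a component through $x$ of the fibre of $v$, and compute $f(C),f^2(C),\dots$ in turn. If some $f^i(C)$ misses $U$, then $n\le i$. If not, then the curves $f^{rj}(C)$ are components of one fibre. So we discover that $C$ is periodic, and Case 1 applies.

Finally, we can tell Cases 2 and 3 apart: as in Corollary \ref{test}, $f$ is hyperbolic if and only if $d_{24}>4d_{12}$.
\end{proof}

\begin{theorem}\label{algorithm}
Given $k$ and $g\in Cr_2(k)$, one can compute a blow-up of $\P^2_{\bar k}$ on which $g$ is algebraically stable, the series $\sum\deg(g^n)t^n$, the minimal polynomial of $\lambda(g)$ and the type of $g$.
\end{theorem}

\begin{proof}
Start with $(X,f)=(\P^2,g)$. Apply Proposition \ref{orbit} to each pair in the finite set $\Ind(f^{-1})\times\Ind(f)$. If there is a destabilizing path, blow it up and repeat. By Proposition \ref{DF} we reach an algebraically stable model $X$ after at most $3(\deg g-1)$ blowing-up rounds.

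The Picard number $\rho$ of $X$ is known. The sequence $\deg(g^n)=\ell\cdot(f^*)^n\ell$, where $f^*$ acts on $\operatorname{Pic}X$, satisfies a linear recurrence of order $\rho$. So its first $2\rho$ terms determine its generating function. The least positive pole of this function is $1/\lambda(g)$, and factorization gives the minimal polynomial. If $\lambda(g)=1$, then $g$ is elliptic if this pole is simple and parabolic otherwise.
\end{proof}

\begin{theorem}\label{time}
If $g\in Cr_2(\Q)$ has degree $d$ and is written with $s$ bits, then the minimal polynomial of $\lambda(g)$ can be computed in time $\exp_{cd}(s)$, where $c$ is an absolute constant.
\end{theorem}

\begin{proof}
By Corollary \ref{test} we may suppose that $g$ is hyperbolic. Consider one round of the algorithm. By Proposition \ref{certificate} there is a certificate whose size is elementary in the length of the description of $(X,f)$. Elimination of quantifiers has elementary cost [He], so a certificate is found in elementary time. By (H3) the bounds in Cases 1 and 2 of Proposition \ref{orbit} are elementary. So are the cost of following the paths and the cost of blowing up all the points of one path in a single operation. Thus each round takes time elementary in the length of its input, and so does the final calculation. There are at most $3d$ rounds.
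\end{proof}

\section{Primes and determinants}

In this section $X=\P^2$, and $g$ is hyperbolic, of degree $d$, and defined over a number field $K$. Put $B=2+\log H(g)$. Implied constants are computable and depend only on $d$ and $[K:\Q]$.

\begin{lemma}\label{selection}
There is a number field $K'$ of degree $O(1)$ over which are defined $g^{-1}$, the points of $\Ind(g^{\pm1})$, and a certificate for $g$ of size $O(1)$. All their coefficients have height $O(B)$, and they can be found in polynomial time.
\end{lemma}

\begin{proof}
By Proposition \ref{certificate} and elimination of quantifiers, the possible data form the fibre over $g$ of one of finitely many constructible sets. These sets are defined over $\Q$ and depend only on $d$. Choose the coordinates of a point of the fibre one at a time. If $z$ consists of $g$ and the coordinates already chosen, then the admissible values of the next coordinate $w$ form a non-empty set described by a Boolean combination of fixed equations $P_i(z,w)=0$. This set contains either a root of one of the non-zero polynomials $P_i(z,\cdot)$, or an integer of size $O(1)$.
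\end{proof}

Fix these data. By (H2), any point within $O(1)$ steps of a point of height $O(B)$ also has height $O(B)$.

\begin{lemma}\label{count}
A simple path $x_0,\dots,x_n$ in $\P^2(K')$ that avoids $Z$, and whose points have height $O(B)$, has length $B^{O(1)}$.
\end{lemma}

\begin{proof}
Let $\kappa$ be a positive integer, to be chosen later, and consider the indices $i$ with $N\kappa\le i\le n-N\kappa$. For a sequence $\mathbf s=(s_1,\dots,s_\kappa)$ of integers with $|s_j|\le N\kappa$, put
\[ \Phi_{\mathbf s}(x)=g^{s_1}(x)\otimes\dots\otimes g^{s_\kappa}(x). \]
Iterating the triples $P$ and $P'$ that define $g$ and $g^{-1}$ expresses $\Phi_{\mathbf s}$ by forms of degree at most $\Delta=\kappa d^{N\kappa}$, with no common zero in $U_{N\kappa}$.

\emph{Step 1. If an irreducible curve $W$ meets $U_{N\kappa}$ and is not contained in $Z$, then for some $\mathbf s$ the vectors $\Phi_{\mathbf s}(x)$, with $x\in W$, span a space of dimension at least $2^\kappa$.}

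Some halving formula holds at a general point of $W$. Comparing degrees gives $\deg g^i(W)\ge2\deg W$ for some $|i|\le N$. Repeating this gives $s_1=0,s_2,\dots,s_\kappa$ such that the degrees $\delta_j$ of the curves $g^{s_j}(W)$ satisfy $\delta_{j+1}\ge2\delta_j$. Let $v_j$ be the ratio of two general linear forms in $g^{s_j}$, so that $v_j$ is a function of degree $\delta_j$ on $W$. A ratio of linear combinations of the square-free monomials in $v_1,\dots,v_j$ has degree at most $\delta_1+\dots+\delta_j<\delta_{j+1}$, so it cannot equal $v_{j+1}$. By induction, the $2^\kappa$ square-free monomials in $v_1,\dots,v_\kappa$ are linearly independent.

\emph{Step 2. Division into classes.}

Let $\fp$ be a prime of $K'$, and scale $P$, $P'$ and the coordinates of points to be primitive at $\fp$. Call $\fp$ \emph{good for $x_i$} if $P(x_{i+s})$ and $P'(x_{i+s})$ are primitive whenever $|s|<N\kappa$. Each prime at which $P(x)$ is not primitive improves the inequality
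\[ 0\le h(g(x))\le d\,h(x)+h(g)+O(1) \]
by at least $\log2/[K':\Q]$, and likewise for $P'$. So only $O(\kappa B)$ primes are not good for a given $x_i$. Fix one prime of $K'$ over each of the first $O(\kappa B)$ rational primes, taking enough of them that one is good for each $x_i$. Their norms are $(\kappa B)^{O(1)}$. So the $x_i$ fall into $(\kappa B)^{O(1)}$ classes $\Sigma$, where the points of one class have a common good prime $\fp$ and are congruent modulo $\fp$.

\emph{Step 3. For every class $\Sigma$ and every $\mathbf s$, the span of $\Phi_{\mathbf s}(\Sigma)$ has dimension $\rho=O((\kappa B)^2)$.}

Suppose that $\rho\ge2$. Take $\rho$ points of $\Sigma$ and a non-zero $\rho\times\rho$ minor of the matrix formed by their images. In a suitable affine chart these points are $\fp$-integral and congruent. Their images are primitive vectors, whose entries are the values of polynomials in two variables with $\fp$-integral coefficients. Expand these polynomials about one of the points. By the Cauchy--Binet formula the minor is divisible by $\fp^e$, where $e\gg\rho^{3/2}$ is the sum of the degrees of the $\rho$ lowest monomials in two variables. By (H1) each image has height $O(\kappa B)$. So the product formula gives $\rho^{3/2}\ll\rho\kappa B+\log\rho!$, which proves the claim.

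\emph{Step 4.} Choose $\kappa=O(\log B)$ so that $2^\kappa$ exceeds the bound of Step 3. Then, for each curve $W$ as in Step 1, some linear form in $\Phi_{\mathbf s}$ vanishes on $\Sigma$ but not on $W$. Taking $W$ to be a general line shows that $\Sigma$ lies on a curve of degree at most $\Delta$. Now take $W$ to be a component of this curve that meets $\Sigma$. B\'ezout's theorem gives $\#(\Sigma\cap W)\le\Delta\deg W$. So $\#\Sigma\le\Delta^2=B^{O(1)}$, and the lemma follows from Step 2.
\end{proof}

We also need a case of Masser's theorem [Ma]. For each $D$ there is an effective $C$ with the following property: if $G$ is an elliptic curve over a number field of degree $\le D$, then at most $C(1+h(G))^{3/2}$ of its points over that field have N\'eron--Tate height $\le1/C$.

\begin{proposition}\label{length}
The points of a destabilizing path $x_0,\dots,x_n$ have height $O(B)$. Moreover $n=B^{O(1)}$, unless $x_0$ lies on a component of $Z$ whose chart has group $\G_a$.
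\end{proposition}

\begin{proof}
If the path avoids $Z$, use \eqref{max} and Lemma \ref{count}. Otherwise we use the notation of Case 1 of Proposition \ref{orbit}; we may suppose that $f^r$ is not the identity on $C$ and that $J$ is not empty. The points $x_{rj_0}$ and $x_{rj_1}$ have height $O(B)$, and hence so does $(j_1-j_0)a$. By Lemma \ref{group} and \eqref{translate}, so does $x_{rj}$ for every $j\in J$. Every point of the path is within $O(1)$ steps of one of these.

Suppose that $G\ne\G_a$, and let $\hat h$ be $h$ on $\G_m$ and the N\'eron--Tate height on an elliptic curve. Since $\hat h((j_1-j_0)a)=O(B)$, there is a $C'=O(1)$ such that the distinct points $(j-j_0)a$, with $j\in J$ and $j-j_0\le(j_1-j_0)/(C'B)$, have $\hat h\le1/C$. There are $O(B^{3/2})$ such points, by (H3) or by Masser's theorem. So $j_1-j_0=O(B^{5/2})$.
\end{proof}

\begin{theorem}\label{maximal}
Let $g\in Cr_2(K)$ have degree $d\ge2$.
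\begin{enumerate}
\item There is a computable $C$, depending only on $d$ and $[K:\Q]$, such that if $\deg(g^p)=d^p$ for one $p\ge C\,H(g)^C$, then $L(g)=\log d$.
\item For fixed $d$ and $K$, whether $L(g)=\log d$ can be decided in polynomial time.
\end{enumerate}
\end{theorem}

\begin{proof}
Degrees are submultiplicative. So, by Proposition \ref{DF}, $L(g)=\log d$ if and only if there is no destabilizing path.

(1) Take $C\ge24$; then $g$ is hyperbolic by Corollary \ref{test}. By Proposition \ref{length} and (H3), every destabilizing path has length $e^{O(B)}$. Now apply Proposition \ref{DF}(2).

(2) If $g$ is not hyperbolic, the answer is no. Otherwise find the data of Lemma \ref{selection} and consider the path from each point $x_0$ of $\Ind(g^{-1})$. Except in the case of $\G_a$, follow it for $B^{O(1)}$ steps, and abandon it if its coordinates become too large to have height $O(B)$. By Proposition \ref{length} this determines whether it ends in $\Ind(g)$.

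In the case of $\G_a$, follow the path $r$ steps at a time until it ends or reaches a point $x$ of $C^\circ$. By subtracting $u(x)$ from each of the $O(1)$ points of $G-u(C^\circ)$ and dividing by $a$, find the least $i\ge1$ such that $u(x)+ia\notin u(C^\circ)$. If there is none, the path never ends. Otherwise jump to $u^{-1}(u(x)+(i-1)a)$, which is a point of the path since $C^\circ\subset U_r$, and resume. Within $r$ steps the path ends or reaches $C-C^\circ$. Since the path is simple, there are $O(1)$ jumps and $O(1)$ other steps, and all the points computed have height $O(B)$.
\end{proof}

\section{Switches and towers}

A \emph{chain} of length $n$ for $g$ is a sequence of bubble points $q,g^\bullet(q),\dots,(g^\bullet)^n(q)=p$, where $q$ is a base point of $g^{-1}$ and $p$ is a base point of $g$. We first show that a long chain forces $\lambda(g)$ to have large degree, and then construct very long chains.

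\begin{lemma}\label{chain}
Let $g$ have degree $d$, with $\lambda=\lambda(g)\ge2$, and put $e=[\Q(\lambda):\Q]$. Suppose that a chain of length $n$ runs from $q_*$ to $p_*$, where $\theta_+\cdot e_{q_*}>0$ and $\theta_-\cdot e_{p_*}\ge\eta>0$. Then $n\le Ce$, where $C$ depends only on $d$ and $\eta$.
\end{lemma}

\begin{proof}
The letter $C$ will denote various such constants. Put $t=1/\lambda\le1/2$. Let $V$ be spanned by $\ell$ and the classes of the base points of $g$, and define $V'$ in the same way for $g^{-1}$. Give both the Euclidean norm for which these bases are orthonormal. The matrix of $g^*:V'\to V$ has integer entries, and its size and entries are at most $C$. Define $S:V'\to V$ by $S\ell=\ell$, by $Se_q=t^{n(q)}e_p$ if a chain of length $n(q)$ runs from $q$ to $p$, and by $Se_q=0$ if no chain starts at $q$.

Let $v$ be the projection of $\theta_+$ to $V'$ and $w$ the projection of $\theta_-$ to $V$. If $z$ is not a base point of $g$, then $\theta_+\cdot e_{g^\bullet z}=t\,\theta_+\cdot e_z$. In particular, if a base point $p$ does not end a chain, then its backward orbit is infinite and $\theta_+\cdot e_p=0$. So the projection of $\theta_+$ to $V$ is $Sv$. Hence
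\[ Av=0,\qquad\text{where } A=g^*-tS. \]
By symmetry $A^\dagger w=0$, where $A^\dagger=g_*-tS^\dagger$ is the adjoint for the intersection form.

List $0$ and the lengths of the chains in increasing order, and let $n_0<n_1\le n$ be consecutive in the list. The list has at most $3d$ members, so it is enough to show that $n_1\le C(n_0+e)$. Suppose that $n_1/(n_0+e)$ is large. Define $S_0$ and $A_0$ like $S$ and $A$, but ignoring the chains of length $\ge n_1$. Then $\|A-A_0\|\le t^{n_1}$.

Each minor of $A_0$ is the value at $t$ of an integer polynomial of degree at most $C(n_0+1)$, the absolute values of whose coefficients have sum at most $C$. Multiply it by a power of $\lambda$ to make it an integer polynomial in $\lambda$, and take the norm. Since the other conjugates of $\lambda$ lie in the unit disc, we find that
\begin{equation}\label{liouville}
\text{every non-zero minor of $A_0$ has absolute value at least } t^{C(n_0+e)}.
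\end{equation}
But $\det A=0$, so $|\det A_0|\le Ct^{n_1}$. Therefore $\det A_0=0$.

If $x\in V$ and $x\cdot\ell=0$, then $\|x\|^2=-g_*x\cdot g_*x\le\|g_*x\|^2$ and $\|g_*x\|\le\|A_0^\dagger x\|+t\|x\|$. So $\|x\|\le2\|A_0^\dagger x\|$. It follows that the kernel of $A_0^\dagger$ is a line, spanned by a vector $w_0$ with $w_0\cdot\ell=1$, and that
\[ \|w-w_0\|\le2\|(A_0^\dagger-A^\dagger)w\|\le3t^{n_1}. \]
Up to sign, the coordinates of $w_0$ are ratios of minors of $A_0$. By \eqref{liouville}, those that are non-zero exceed $3t^{n_1}$ in absolute value. Since $w\cdot e_p\ge0$, we get $w_0\cdot e_p\ge0$ for every base point $p$. Also $w_0\cdot e_{p_*}\ge\eta-3t^{n_1}>0$. But then
\[ 0=w_0\cdot(A_0-A)v=-t\sum t^{n(q)}(v\cdot e_q)(w_0\cdot e_p)<0, \]
where the sum is over the ignored chains, which include the one from $q_*$ to $p_*$. This is a contradiction.
\end{proof}

The \emph{switch} is the monomial transformation
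\[ \tau(x:y:z)=(x^3:x^2y:y^2z),\qquad\tau^{-1}(x:y:z)=(xy^2:y^3:x^2z). \]
Its \emph{inputs} are the two points of $\Ind(\tau)$ and its \emph{outputs} are the two points of $\Ind(\tau^{-1})$. The \emph{main} input and output are both $(0:0:1)$, with local coordinates $(x,y)$, where $z=1$. The \emph{side} input is $(0:1:0)$, with coordinates $(x/y,z/y)$. The side output is $(1:0:0)$, with coordinates $(y/x,z/x)$. We write $(x',y')$ for either pair of side coordinates.

A \emph{direction} at a point is a point of the exceptional curve $E$ over it. At an origin we name it by its slope $s=x/y$ or $x'/y'$. Let $z_0$ and $z_\infty$ be the directions $0$ and $\infty$ at the main point. They have local coordinates $(s,y)$ and $(1/s,x)$, respectively. Call a direction \emph{free} if it is not tangent to a coordinate axis. Direct substitution gives the following.

\begin{enumerate}
\item[(S1)] From main input to main output, $\tau$ is $(s,y)\mapsto(s,s^2y)$. It fixes each free direction and is a local isomorphism there.
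\item[(S2)] From side input to main output, $\tau$ is given by $(s,y/s)=(x',x'/y')$. It takes the free directions at the side input, by local isomorphisms, to the free directions at $z_0$.
\item[(S3)] From main input to side output, $\tau$ is given by $(x',x'/y')=(1/s,sx)$. It takes the free directions at $z_\infty$, by local isomorphisms, to the free directions at the side output.
\item[(S4)] $z_0$ is a base point of $\tau^{-1}$, and $z_\infty$ is a base point of $\tau$.
\end{enumerate}

A \emph{circuit} consists of finitely many copies of $\tau$ and $\tau^{-1}$, together with \emph{wires}. (For $\tau^{-1}$ the inputs and outputs are interchanged.) A wire runs from an output to an input, and is labelled by an element of $GL_2$, which is regarded as a map between the two systems of local coordinates. Each input and each output lies on exactly one wire. An \emph{open} circuit has also one loose beginning of a wire, its entrance, and one loose end, its exit. Open circuits can be concatenated, by composing the labels of the wires that are joined. They can be reversed, by inverting all the switches and labels.

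A bubble point over an input or output travels through a circuit as follows. Along a wire it is moved by the label. Through a switch it is moved by $(\tau^{\pm1})^\bullet$, provided that it is not a base point and that its image lies over an output. An open circuit \emph{computes} a linear map $A$ \emph{along} a direction $s$ if every bubble point $z$ that is equal or infinitely near to $s$ travels from the entrance to the exit and emerges as $A^\bullet(z)$.

Put $T_c(x,y)=(x+cy,y)$, so that $T_c$ adds $c$ to slopes.

\begin{lemma}\label{circuit}
For each $j\ge0$ there is an open circuit $\mathcal C_j$, with labels in $GL_2(\Q(a))$, that has the following property for every integer $a\ge2$. Put $n=\exp_j(a)$. Then $\mathcal C_j$ computes $T_{1/n}$ along every positive rational direction, and on the way the depth of a point never exceeds its initial value by more than $j$.
\end{lemma}

\begin{proof}
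Let $\mathcal C_0$ be a single wire labelled $T_{1/a}$. Suppose that $\mathcal C_j$ has been constructed. The map $Q(x,y)=(2x+y,x+y)$ takes the slopes $0$ and $\infty$ to $1$ and $2$. For $\mu=1,2$ define an open circuit $\mathcal L_\mu$ as follows. Take a new switch, and join its main output to its main input through a wire $Q$, then $\mathcal C_j$, then a wire $\mu Q^{-1}$. The entrance and exit are the side input and side output.

Let $z$ enter $\mathcal L_\mu$ over a free direction. By (S2) it reaches the main output over a free direction at $z_0$, with its depth increased by $1$. It then passes through $\mathcal C_j$ exactly $n$ times, entering over the slopes $1,1+1/n,\dots,2-1/n$. Between these passages it goes through the switch by (S1). After the last passage it reaches the main input over $z_\infty$. It has been moved from $z_0$ to $z_\infty$ by the local isomorphism
\[ \gamma_\mu=W_\mu(\tau W_\mu)^{n-1},\qquad W_\mu=\mu Q^{-1}T_{1/n}Q. \]
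This map preserves $E$ and permutes the lines through the origin. So it takes the axes at $z_0$ to the axes at $z_\infty$, and free directions to free directions. By (S3), the point now leaves through the side output, with its original depth.

Scalars commute with $\tau$ in the main coordinates, so $\gamma_2=\gamma_1\circ2^n$. By (S2), the scalar $2^n$ at the main output corresponds to $\Delta(x',y')=(x',2^{-n}y')$ at the side input. So $z$ emerges from $\mathcal L_2$ exactly as $\Delta^\bullet(z)$ emerges from $\mathcal L_1$. Therefore the circuit $\mathcal D$ that consists of $\mathcal L_2$ followed by the reverse of $\mathcal L_1$ computes $\Delta$ along every free direction. Its reverse computes $\Delta^{-1}$ along every free direction.

Let $\mathcal C_{j+1}$ be $\mathcal D$, followed by a wire $T_1$, followed by the reverse of $\mathcal D$. It computes $\Delta^{-1}T_1\Delta=T_{1/2^n}$ along every positive rational direction, and it raises depths by at most $j+1$.
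\end{proof}

To turn a circuit into a single Cremona transformation we need to interpolate jets. The use of shears and overshears in the next proof is borrowed from Anders\'en and Lempert [AL].

\begin{lemma}\label{jets}
Let $k$ have characteristic $0$. Let $q_1,\dots,q_m$ be distinct points of $\P^2(k)$, and likewise $p_1,\dots,p_m$. Suppose that we are given, for each $i$, the $R$-jet over $k$ of a local isomorphism from $q_i$ to $p_i$. Then some element of $Cr_2(k)$ is a local isomorphism at every $q_i$ and has these jets.
\end{lemma}

\begin{proof}
Choose an affine plane that contains all the points. The maps $(x,y+b(x))$, in varying linear coordinates, generate a group that is transitive on $m$-tuples of distinct points. So we may suppose that $q_i=p_i$, that $p_1$ is the origin, and that the jets at the other points are trivial.

Let $(x,y)$ be any linear coordinates such that $x$ separates the points. By Hermite interpolation, maps of the form $(x,b_1(x)y+b_2(x))$ realize the invertible jets $(x,y+cx^r)$ and $(x,y+cx^{r-1}y)$ at the origin, with trivial jets at the other points. For $r=1$ these jets generate $GL_2(k)$. For $r\ge2$ their leading terms add under composition. So, by induction on $r$, it is enough to show that the vector fields $x^r\partial_y$ and $x^{r-1}y\partial_y$ span all homogeneous fields of degree $r$ as the coordinates vary. The divergences $x^{r-1}$ of the second kind span the forms of degree $r-1$. The fields of divergence zero are Hamiltonian, and the Hamiltonians $x^{r+1}$ of the first kind span the forms of degree $r+1$.
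\end{proof}

\begin{theorem}\label{tower}
For every $j$ there is a $g_a\in Cr_2(\Q(a))$ such that, for all sufficiently large integers $a$, the algebraic number $\lambda(g_a)$ has degree at least $\exp_j(a)$.
\end{theorem}

\begin{proof}
Form $\mathcal L_1$ from $\mathcal C_j$ as in Lemma \ref{circuit}, and close it up by joining its exit to its entrance. Put $n=\exp_j(a)$. The point $z_0$ over the main output of the outer switch travels to the point $z_\infty$ over its main input. On the way it passes through switches at least $n-1$ times, and its depth never exceeds $R=j+1$.

\emph{Step 1: the switches.} Let $\tau_1,\dots,\tau_m$ be the switches of the closed circuit. Put
\[ \Phi=\tau_mA_{m-1}\tau_{m-1}\cdots A_1\tau_1, \]
with $A_i\in PGL_3(\Q)$ general, and write $\Phi=\Phi_i^+\tau_i\Phi_i^-$. Since $PGL_3$ is doubly transitive, we can arrange that $(\Phi_i^-)^{-1}$ is a local isomorphism at the inputs of $\tau_i$ and that $\Phi_i^+$ is one at its outputs. We can also arrange that these maps transport the inputs to a set $I$ of $2m$ distinct points, and the outputs to a set $O$ of $2m$ distinct points.

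Computing $\Phi^*\ell$ and $\Phi_*\ell$ one factor at a time shows that the base points of $\Phi^{\pm1}$ are the transported base points of the $\tau_i^{\pm1}$. In particular $\Ind(\Phi)=I$ and $\Ind(\Phi^{-1})=O$. Moreover, a passage through any switch is transported to an application of $\Phi^\bullet$. Note that $\Phi$ does not depend on $a$.

\emph{Step 2: the wires.} By Lemma \ref{jets} there is a $\psi\in Cr_2(\Q(a))$ that is a local isomorphism at each point of $O$, takes it to the point of $I$ to which it is wired, and has as its $R$-jet there the label of the wire, in the transported coordinates. The action of a local isomorphism on bubble points of depth $\le R$ depends only on its $R$-jet. Put $g=\psi\Phi$. For all but finitely many integers $a$ these properties survive specialization. Then $g^\bullet$ follows the circuit, so that $g_a$ has a chain of length at least $n-1$ from $q_*=\psi^\bullet(z_0)$ to $p_*=z_\infty$.

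To see that these are base points, use (S4). We have $g^*e_{q_*}\cdot\ell=\Phi^*e_{z_0}\cdot\ell>0$. Since $\psi$ has no base point over $O$, we also have $g_*e_{p_*}\cdot\ell=(\deg\psi)\,\Phi_*e_{p_*}\cdot\ell>0$.

\emph{Step 3: making $\lambda$ large.} We claim that $\psi$ can be chosen so that $\lambda(g_a)$ exceeds any given constant for all large $a$. Start with any choice, and put $f=\psi\Phi$ and $\delta=\deg f$. Choose coordinates over $\Q(a)$ in which $\omega=(0:1:0)$ is a general point, and in which $I$ and $\Ind(f^{-1})$ lie in the affine plane. Then $\omega\notin\Ind(f)$, the map $f^{-1}$ is a local isomorphism at $\omega$, and $\omega'=f^{-1}(\omega)$ is different from $\omega$ and from the points of $\Ind(f^{-1})$.

Let $\chi=(x,y+b(x))$, where $b$ has large degree $\nu$ and vanishes to order $R+1$ at the $x$-coordinates of the points of $I\cup\Ind(f^{-1})$. The base points of $\chi^{\pm1}$ lie over $\omega$. Replace $\psi$ by $\chi\psi$; this does not change the jets. Now $g=\chi f$. If $f_*\ell=\delta\ell-\sum m_qe_q$, then
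\begin{align*}
g^*\ell&=\nu f^*\ell-(\text{terms over }\omega'),\\
g_*\ell&=\nu\delta\ell-(\text{terms over }\omega)-\textstyle\sum m_qe_{\chi^\bullet q}.
\end{align*}
So $\deg g=\nu\delta$, and the Cauchy--Schwarz inequality gives
\[ \deg(g^2)=g^*\ell\cdot g_*\ell\ge\nu(\nu-1)\delta^2. \]
These two degrees are unchanged by all but finitely many specializations. So $\lambda(g_a)\ge(\nu-1)/4$ by \eqref{xie}.

\emph{Step 4: positivity.} Specialize $a$ and write $g=g_a$. Let $p$ be a base point of $\Phi$, and write $\Phi_*e_p=m_p\ell-\sum c_qe_q$, where $m_p\ge1$ and the points $q$ lie over $O$. From $g^*\theta_-=\lambda\theta_-$ we get $\Phi_*\theta_-=\lambda^{-1}\psi^*\theta_-$. Hence
\[ \theta_-\cdot e_p=\Phi_*\theta_-\cdot\Phi_*e_p=m_p\,\theta_-\cdot\Phi^*\ell-\lambda^{-1}\sum c_q\,\theta_-\cdot e_{\psi^\bullet q}\ \ge\ \frac1{2\deg\Phi}-\frac{\sum|c_q|}{\lambda}. \]
Here we used the Cauchy--Schwarz inequality in the form $\theta_-\cdot\Phi^*\ell\ge\deg\Phi-\sqrt{(\deg\Phi)^2-1}$. The $c_q$ depend only on $\Phi$. So by Step 3 we may suppose that $\lambda\ge2$ and that $\theta_-\cdot e_{p_*}\ge1/(4\deg\Phi)$.

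The map $\psi^{-1}\Phi^{-1}$ has the same form as $g$, and its class $\theta_-$ is a positive multiple of $\psi^*\theta_+(g)$. So, for $\nu$ large, the same argument gives $\theta_+\cdot e_{q_*}=\psi^*\theta_+\cdot e_{z_0}>0$.

Lemma \ref{chain} now shows that $[\Q(\lambda(g_a)):\Q]\ge(\exp_j(a)-1)/C$, where $C$ does not depend on $a$. Carrying out the construction with $j+1$ in place of $j$ proves the theorem.
\end{proof}

The maps $g_a$ have bounded degree and are written with $O(\log a)$ bits. The degree of $\lambda(g_a)$ is at most the Picard number of any algebraically stable model. So stable models, like minimal polynomials, can always be computed, but their size has no elementary bound.

\end{document}
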